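\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\F}{\mathbb F}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\rH}{\mathrm H}
\newcommand{\bH}{\overline{\mathrm H}}
\newcommand{\Bad}{\mathrm{Bad}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
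\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dv}{div}

\title[Manin's conjecture for del Pezzo surfaces of low degree]{Homological stability for rational curves and\\ Manin's conjecture for split del Pezzo surfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an \'etale homological stability theorem, with a linear stable range, for spaces of rational curves on del Pezzo surfaces in large characteristic. It applies to the curve classes near the anticanonical ray, where the linear systems used in the homological sieve have negative expected dimension.

As an application, we prove Manin's conjecture over $\F_q(t)$, with Peyre's constant, for every split del Pezzo surface over $\F_q$ of degree $1$, $2$, $3$ or $4$, provided the characteristic exceeds an absolute constant. The count runs over the whole nef cone.
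\end{abstract}
\maketitle

\part*{Introduction}

Counting rational curves on a Fano variety over a finite field by the trace formula requires two things: an exponential bound for the Betti numbers of the spaces of curves, and a description of their compactly supported cohomology in a linear range of top degrees. The first is available in general \cite{Katz,DLTT25,FHL26}. For del Pezzo surfaces, the second has been obtained by a homological sieve \cite{DT24,DLTT25,FHL26}, in which a curve is a solution of a linear system depending on its intersections with the exceptional curves. The sieve needs this system to have positive expected dimension. In degree at most three, that fails on an open set of classes containing the anticanonical ray.

This paper treats those classes. Let $S$ be a split del Pezzo surface of degree at most four over $\F_q$, of characteristic $p$. Write it as the blow-up of $\PP^2$ at points $p_1,\dots,p_r$, with hyperplane class $H$ and exceptional curves $E_i$. The \emph{degree} of a class $\nu$ is $h(\nu)=-K_S\cdot\nu$, and a \emph{line} is a $(-1)$-curve. A map $\PP^1\to S$ is \emph{special} if its image lies in a rational curve of degree at most two.

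For $\nu=dH-\sum k_iE_i$, let $X_\nu$ parametrize pairs $(s,D)$ as follows. The first entry is a triple of binary forms of degree $d$, up to a scalar, possibly with common zeros, that induces a nonspecial map to $S$. The second is a tuple of disjoint divisors $D_i\subset\PP^1$ of degrees $k_i$ such that $s$ is proportional to $p_i$ along $D_i$. The space $M_\nu$ of nonspecial maps of class $\nu$ is open in $X_\nu$.

\begin{maintheorem}[Stability]\label{thm:A}
For every $\varepsilon>0$ there are $\delta>0$, $p_0$ and $h_0$ with the following property. Suppose that $p\geqslant p_0$, that $h=h(\nu)\geqslant h_0$, that all $k_i\geqslant0$, and that $E\cdot\nu\geqslant\varepsilon h$ for every line $E$ other than $E_1,\dots,E_r$. Then multiplication of $s$ by a linear form induces Frobenius-equivariant isomorphisms
\[
\rH_c^{j-6}(X_{\nu-H})(-3)\cong\rH_c^{j}(X_\nu)\qquad\text{for } j\geqslant2(h+2)-\delta h .
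\]
\end{maintheorem}

Iterating the theorem increases $d$ until the linear system has positive expected dimension, and the points can then be counted directly. The proof does not solve the linear system. We show that a class of lowest degree obstructing stability survives a suitable degeneration of the curve, and then that it cannot survive a bounded number of them.

\section*{Application to Manin's conjecture}

A point of $S(\F_q(t))$ is a morphism $\PP^1\to S$, and its anticanonical height is the degree of that morphism. Let $U\subset S$ be the complement of the finitely many rational curves of degree one. These are the lines and, when $K_S^2=1$, the singular anticanonical curves. Let $N(U,n)$ be the number of points of $U(\F_q(t))$ of height at most $n$. The conjecture of Manin and Peyre \cite{FMT89,Pey95,LT26} predicts
\[
N(U,n)\sim(1-q^{-1})^{-1}\alpha(S)\,\tau(S)\,q^nn^{\rho-1}.
\]
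Here $\rho=r+1$ is the Picard rank, $\alpha(S)$ is $\rho$ times the volume of the set of nef classes of degree at most one, and
\[
\tau(S)=q^2(1-q^{-1})^{-\rho}\prod_{c\in|\PP^1|}(1-q_c^{-1})^{\rho}\,\frac{\#S(\F_{q_c})}{q_c^2},\qquad q_c=q^{\deg c}.
\]

Das--Lehmann--Tanimoto--Tosteson \cite{DLTT25} proved a version of this for $K_S^2=4$. They restrict the count to a cone obtained by shrinking the nef cone by an amount $\varepsilon$, and assume that $q^\varepsilon$ is large. Feng and Hase-Liu \cite{FHL26} extended that theorem to base curves of any genus. Our second theorem reaches all lower degrees and needs no shrinking. For a nef class $\alpha$, let $m(\alpha)$ be the minimum of $E\cdot\alpha$ over all lines $E$.

\begin{maintheorem}\label{thm:B}
There are absolute constants $p_0$ and $\delta>0$ with the following property. Let $q$ be a power of a prime $p\geqslant p_0$, and let $S$ be a split del Pezzo surface over $\F_q$ with $1\leqslant K_S^2\leqslant4$. Then for every nef class $\alpha$,
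\begin{equation}\label{eq:heights}
\#M_\alpha(\F_q)=q^{h(\alpha)}\bigl(\tau(S)+O(q^{-\delta m(\alpha)})\bigr),\tag{1}
\end{equation}
and as $n\to\infty$,
\[
N(U,n)=(1-q^{-1})^{-1}\alpha(S)\,\tau(S)\,q^nn^{\rho-1}\bigl(1+O(1/n)\bigr).
\]
The implied constants depend only on $S$ and $q$.
\end{maintheorem}

Formula \eqref{eq:heights} is Peyre's all the heights form of the conjecture \cite{Pey21}. We know of no earlier asymptotic formula for a smooth del Pezzo surface of degree one or two over any global field. Unlike \cite{FHL26}, we treat only the base curve $\PP^1$, and we need the characteristic, not just $q$, to be large. We have not made $p_0$ explicit.

\subsubsection*{Related work in the function field setting}
Split del Pezzo surfaces of degree at least six are toric and are covered by \cite{Bou11}. The quintic case is treated in \cite{Tan25,BFG26}, and certain quartic fibrations in \cite{Tan26a}. In low degree, \cite{Tan25} gives lower bounds of the expected order, and \cite{Gla25,Tan26b} give upper bounds of the form $q^{(1+\varepsilon)n}$ for $q$ large in terms of $\varepsilon$.

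Several ingredients below have precedents. The space $X_\nu$ is essentially the linear model of \cite{DT24,DLTT25}. We rely on the classification of components of spaces of rational curves in \cite{Tes09,BLRT23}. General points are used to control how sections break in \cite{LT24}. Proposition \ref{prop:interp} is related to the characteristic zero estimates of \cite{LRT} and to the use of large characteristic in \cite{Tan26b}. The local models of Section \ref{sec:force} are an elementary case of the Drinfeld--Grinberg--Kazhdan theorem \cite{Dri02}. That a stabilization map acts nilpotently on its own cone is a familiar device in homological stability.

\subsection*{Conventions}
We put $\Bbbk=\overline{\F}_q$, and $\Omega$ is an algebraically closed extension of $\Bbbk$ that we enlarge when necessary. Cohomology is geometric, with coefficients in $\Ql$. Points $y_1,\dots,y_j$ of $S$ are \emph{jointly generic} over a field if they have transcendence degree $2j$ over it; the default field is $\Bbbk$. A map $f\colon\PP^1\to S$ is \emph{$m$-free} if $\rH^1(f^*T_S(-\lceil m\rceil))=0$, and \emph{free} if it is $1$-free. A \emph{conic class} is the class of a fibre of a conic bundle on $S$. We fix a norm on $\operatorname{Pic}S$, so that $\|\beta\|=O(h(\beta))$ for effective $\beta$. The letter $C$ denotes constants that depend only on $\varepsilon$.

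\part{Homological stability}

\section{Outline of the proof}

We show by induction on $i$ that the relative cohomology of $(X_\nu,X_{\nu-H})$ vanishes in degree $i$. The induction is carried out with arbitrary conditions imposed on jets of $s$. A class $\xi$ of lowest degree extends across the divisors on which the curve acquires a free bubble (Section \ref{sec:glue}). Section \ref{sec:force} shows that if $\xi\neq0$, then it stays nonzero on such a divisor, and that we have some control over the class of the bubble. After a bounded number of steps the accumulated bubble can be deformed to one containing a plane conic. Attaching a plane conic is the square of the stabilization map, which kills $\xi$.

This requires control of the limits of curves outside a set of codimension proportional to $h$. Such control fails on $X_\nu$ itself, because curves can collapse onto multiple covers of lines. We therefore make the curves pass through a large number of generic points, slightly more than $h/3$ in the main case. Section \ref{sec:interp} shows that this many points can be imposed, and Section \ref{sec:limits} shows that they give the collapsed curves large codimension.

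\section{Preliminaries}

\subsection{Curves of low degree}

\begin{lemma}\label{lem:facts}
If $p$ exceeds an absolute constant, the following hold over $\Omega$.
\begin{enumerate}[(a)]
\item There are finitely many rational curves of degree one, and finitely many rational curves of degree two through any given point.
\item The nonconstant maps of class $\alpha$ whose image is not a curve of degree one form a family of dimension at most $h(\alpha)+2$. Hence a rational curve of degree $e$ contains at most $e-1$ jointly generic points, and only finitely many contain $e-1$ given ones.
\item A rational curve of degree at most four is free if it contains a generic point, and $2$-free if it contains two jointly generic points.
\item Every nef class of degree at least three contains a free map. Its nonspecial maps lie on a single irreducible component of $\Mor(\PP^1,S)$.
\item A nonconstant family of rational curves of degree two, parametrized by a rational curve, lies in a conic bundle.
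\end{enumerate}
\end{lemma}

\begin{proof}
For $p\geqslant11$, parts (b), (d) and the first half of (a) are contained in \cite[Theorems 1.1, 1.2, 1.5]{BLRT23}. The same results show that the general member of a family of curves of degree two is free. Its pulled back tangent bundle is $\cO(2)\oplus\cO$, so it does not move with a point fixed. This completes (a). Part (c) holds in characteristic zero \cite[Chapter 4]{Deb01}. It is a constructible condition on the points $p_i$, so it holds for large $p$.

For (e), a curve of degree two outside the conic bundles lies in $|-K|$ on a surface of degree two (either $S$ or a contraction of $S$), or in $|-2K_S|$ with $K_S^2=1$ \cite[Section 3]{BLRT23}. It is therefore the preimage of a hyperplane section under a double cover branched along a smooth canonical curve $\Gamma$ of genus $3$ or $4$. Since the preimage is irreducible and rational, the hyperplane cuts out $2A+A'$ on $\Gamma$, with $\deg A'=2$ and $\deg A\leqslant2$. In a rational family the classes of $A$ and $A'$ are constant. As $\Gamma$ is not hyperelliptic, $A$ and $A'$ are themselves constant.
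\end{proof}

\subsection{The linear model}

Write $\PP^2=\PP(V)$, and let $V_i\subset V$ be the line of $p_i$. Put $P_d=\PP(\rH^0(\PP^1,V(d)))$. Let $\cX_\nu\subset P_d\times\prod\Sym^{k_i}\PP^1$ be the closed subscheme on which $s|_{D_i}$ takes values in $V_i$ for all $i$. It contains $X_\nu$ as an open subscheme. We write $x_i$ for an equation of $D_i$. For $a\in\PP^1$, multiplication of $s$ by a linear form vanishing at $a$ is a closed embedding
\[
\mu_a\colon X_{\nu-H}\longrightarrow X_\nu .
\]

Let $(s,D)\in X_\nu$. Write $B$ for the base divisor of $s$ and $f\colon\PP^1\to S$ for the induced map, so that $D_i\leqslant B+f^*E_i$. We call $(s,D)$ \emph{honest} at $b\in\PP^1$ if $b\notin B$ and $D_i=f^*E_i$ near $b$ for all $i$. The number of points at which it is not honest is at most the \emph{defect}
\[
\df(s,D)=\deg B+\sum_i\deg(f^*E_i-D_i)^+ .
\]

\begin{lemma}\label{lem:defect}
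We have $\|\nu-[f]\|\leqslant C\df(s,D)$ and $h(f)+\deg B\leqslant h(\nu)-\df(s,D)$. In particular, the locus of defect $j$ in $X_\nu$ has dimension at most $h(\nu)+2-j$.
\end{lemma}

\begin{proof}
The $D_i$ are disjoint, so $\sum\deg(D_i-f^*E_i)^+\leqslant\deg B$. Both inequalities follow, since $h(\nu)-h(f)=3\deg B+\sum\deg(f^*E_i-D_i)$. Finally, $f$ and $B$ determine $(s,D)$ up to finitely many choices.
\end{proof}

Let $\cS$ be the quotient stack by $\Gm^{r+1}$ of the smooth variety of tuples $(s,x_i,z_i)$, with $s\in V$, $x_i\in\Aff^1$ and $z_i\in V/V_i$, such that $s\bmod V_i=x_iz_i$ and at most one $x_i$ vanishes. It contains $S$ as an open substack with complement of codimension two. The locus where no $x_i$ vanishes is $[V/\Gm]$. A point of $X_\nu$ is a map $\PP^1\to\cS$, and it is honest at $b$ exactly when it sends $b$ into $S$. The pullback of the tangent complex of $\cS$ is a sheaf $\mathcal N$ of rank two. We call $(s,D)$ \emph{$m$-free} if $\rH^1(\mathcal N(-\lceil m\rceil))=0$.

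\begin{lemma}\label{lem:free}
\begin{enumerate}[(a)]
\item Let $\Sigma$ be a divisor of degree at most $m$. The restriction map from $X_\nu$ to the stack of maps $\Sigma\to\cS$ is smooth at every $m$-free point. The same holds when $\Sigma$ varies in a family.
\item Let $\Xi$ be the part of $\sum D_i$ supported where $(s,D)$ is not honest. If $f$ is $(m+\deg\Xi)$-free, then $(s,D)$ is $m$-free.
\end{enumerate}
\end{lemma}

\begin{proof}
The obstructions in (a) lie in $\rH^1(\mathcal N(-\Sigma))$. For (b), up to torsion $\mathcal N$ is $\widetilde V/\cO s$. Here $\widetilde V\subset V(d)$ consists of the sections whose image in $V/V_i$ is, along $D_i$, a multiple of $z_i$. At honest points this quotient is $f^*T_S$, and $\widetilde V$ contains every section vanishing on $\sum D_i$. Multiplication by an equation of $B$ therefore gives a generically bijective map $f^*T_S(-\Xi)\to\widetilde V/\cO s$.
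\end{proof}

\subsection{A cohomological lemma}

\begin{lemma}\label{lem:fibre}
Let $\lambda\colon Y\to T$ be smooth, let $Y'\subset Y$ be closed and smooth over $T$, and let $\cK\in D^b_c(T)$. For a point $\omega\in T$, not necessarily closed, let $a(\omega)$ be the lowest degree in which the geometric fibre $(Y_\omega,Y'_\omega)$ has cohomology. Let $b(\omega)$ be the lowest degree in which $\cK$ has a nonzero costalk at $\omega$.

If $a+b\geqslant i$ everywhere, then $\rH^j(Y,Y';\lambda^*\cK)=0$ for $j<i$. If moreover $a+b>i$ at all nongeneric points, then $\rH^i(Y,Y';\lambda^*\cK)$ injects into the sum of the corresponding groups for the geometric generic fibres.
\end{lemma}

\begin{proof}
By generic base change \cite{Del77}, we can divide $T$ into smooth connected strata on which the costalks of $\cK$ are lisse, and over which the direct image for the pair is lisse and commutes with base change. By smooth base change, the cohomology supported over a stratum is the cohomology of that stratum with coefficients in a lisse complex concentrated in degrees $\geqslant a+b$. Finally, the sections of a lisse sheaf inject into its generic stalk.
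\end{proof}

If $T$ is smooth and $\cK=\Ql$, then $b(\omega)=2\codim\omega$. If $\cK[N]\in{}^pD^{\geqslant0}$, then $b(\omega)\geqslant N-\dim\overline{\{\omega\}}$. We also apply the lemma when $T$ is the quotient of a space of jets by its group of units, using invariant strata. The fibres of $\lambda$ are then torsors, under connected stabilizers, over the preimages of orbits. This does not change the lowest nonzero cohomology group, and we will not mention it again.

\section{Interpolation in large characteristic}\label{sec:interp}

Put $n(\alpha)=\min\bigl(h(\alpha)/3,\ \min_FF\cdot\alpha\bigr)$, where $F$ runs over the conic classes.

\begin{prop}\label{prop:interp}
Let $\eta>0$ be small in terms of $\varepsilon$, and let $p$ and $h=h(\alpha)$ be large in terms of $\eta$. If $F\cdot\alpha\geqslant\varepsilon h$ for all conic classes $F$, then the maps in $M_\alpha$ that are not $(n(\alpha)+4\eta h)$-free form a closed subset of dimension at most $(1-\eta)h$.
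\end{prop}

\begin{proof}
Suppose that a component $W$ of this subset has dimension $w>(1-\eta)h$. Let $f$ be its generic point, and let $c_1,c_2,\dots\in\PP^1$ be algebraically independent over $\Bbbk(f)$. Let $K_j$ be the algebraic closure of $\Bbbk(c_1,f(c_1),\dots,c_j,f(c_j))$. The numbers $\trdeg(K_j/K_{j-1})-1$ are at most two, are nonincreasing by symmetry, and have sum $w$. Let $n_2$ of them equal two and $n_1$ of them equal one, so that $w=2n_2+n_1$.

\emph{Step 1: $n_2\geqslant n(\alpha)+6\eta h$.} This is clear if $n_1\leqslant1$, so assume $n_1\geqslant2$. Over $K_{n_2+1}$, the locus of a further point $(c,f(c))$ is an irreducible surface $Y\subset\PP^1\times S$. Over the field obtained from any $n_2$ of the first $n_2+1$ points, the locus is also an irreducible surface, so it equals $Y$. Thus each $(c_j,f(c_j))$ is a generic point of $Y$ over some algebraically closed field of definition. In particular it is a smooth point of $Y$.

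Put $N=w-n_2-1\geqslant1$. Over $K_N$, the graph of $f$ moves in a one-dimensional family of sections of $Y$ through $N$ smooth points. Its lift $\sigma$ to a resolution $\widetilde Y$ therefore has $\sigma^2\geqslant N$. Suppose that $Y$ has class $\cO(\lambda)\boxtimes\Gamma$, and put $e=h(\Gamma)$. The divisor $e\sigma+K_S$ on $\widetilde Y$ is orthogonal to the fibres over $\PP^1$, so the Hodge index theorem gives
\begin{equation}\label{eq:hodge}
w-n_2-1\leqslant\sigma^2\leqslant\frac{2h}{e}-\frac{\lambda K_S^2}{e^2}.
\end{equation}
If $e\geqslant4$, this proves the claim.

Suppose $e=3$. Then $Y$ depends on at most $C(\lambda+1)$ parameters. For given $Y$, the section depends on at most $\sigma^2+1\leqslant2h/3+1$ parameters. So $\lambda\geqslant h/C$, and \eqref{eq:hodge} proves the claim for small $\eta$.

Suppose $e\leqslant2$. The surface $\widetilde Y$ contains a smooth rational curve of positive square, so it is rational and $\sigma$ moves in a linear system. This system has degree one on the generic fibre, which is therefore rational. The fibres are not constant, since $f$ is nonspecial. By Lemma \ref{lem:facts}(a) and (e), they belong to a conic bundle, of class $F$ say. Then $Y$ is a base change of this bundle. It has only singularities of type $A$, and its relative canonical class is the pullback of $K_S+2F$. Adjunction gives $\sigma^2\leqslant h-2F\cdot\alpha$. Hence $n_2\geqslant2F\cdot\alpha-\eta h-1$, which again suffices.

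\emph{Step 2: inseparability.} The surfaces $S$ form a bounded family. So there are an embedding of $S$ by $-3K_S$ and an exact sequence $0\to\Omega_S\to\cO(b)^{u}\to\cO(b')^{u'}$, with locally free cokernel, in which all the integers are absolutely bounded. By Serre duality, $f$ fails to be $m$-free exactly when $f^*\Omega_S(m-2)$ has a nonzero section. The pairs consisting of $f$ and such a section form an open subset of an affine scheme defined by $O(h)$ equations of bounded degree in $O(h)$ variables. By B\'ezout's theorem and linear projection, $W$ has degree at most $C^h$.

Evaluation at $c_1,\dots,c_{n_2}$ maps $W$ dominantly to $S^{n_2}$. By Step 1 and the failure of freeness, its differential has corank at least $\eta h$. Choose two ratios of linear coordinates on each factor $S$, and complete their pullbacks, by further such ratios, to a transcendence basis of the function field of $W$. The resulting finite extension has degree at most $\deg W$. Its module of differentials has dimension at least $\eta h$, so its degree is at least $p^{\eta h}$. For large $p$ this is a contradiction.
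\end{proof}

\section{Conditions and their limits}\label{sec:limits}

For the rest of Part 1, fix a class $\nu_0$ as in Theorem \ref{thm:A}, and put $h=h(\nu_0)$. A conic class is a sum of two lines that are not both among the $E_i$, so $F\cdot\nu_0\geqslant\varepsilon h$. Take $\eta<\varepsilon/2$ as in Proposition \ref{prop:interp} for $\varepsilon/2$. Choose constants $\theta\ll\delta_1\ll\delta_2\ll\eta$, each small in terms of the next, and put
\[
n=\lceil n(\nu_0)+\eta h\rceil .
\]
We also fix a point $a\in\PP^1(\Bbbk)$.

\begin{definition}
A \emph{datum} consists of a class $\nu$, a divisor $\Sigma=\Sigma_0\sqcup\Sigma_1$ on $\PP^1_\Omega\setminus\{a\}$, and $\gamma\in V\otimes\cO_\Sigma$. We require that $\Sigma_0=c_1+\dots+c_{n_0}$ be reduced, and that the points $y_j=[\gamma(c_j)]$ be jointly generic over $\Bbbk(c_1,\dots,c_{n_0})$. The \emph{size} of the datum is $\|\nu-\nu_0\|+|n_0-n|+\deg\Sigma_1$. We put
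\[
X_\nu(\Sigma,\gamma)=\{(s,D)\in X_\nu: D\cap\Sigma=\emptyset,\ s|_\Sigma\in\cO_\Sigma^\times\gamma\}.
\]
We write $(\Sigma+c,\gamma+y)$ when a point $c$ with value $y$ is added to $\Sigma_1$.
\end{definition}

\begin{definition}
A point $s\in P_d$ is \emph{good} if its map $f$ is nonspecial and $(n+2\eta h)$-free, if $\deg B+\|[f]-\nu_0\|\leqslant\delta_2h$, and if $\deg f^*E_i-\#\operatorname{supp}f^*E_i\leqslant\delta_2h$ for all $i$.
\end{definition}

Among $(n+2\eta h)$-free maps, the last condition fails in codimension at least $\delta_2h$. Indeed, if it fails, then $f^*E_i$ contains a divisor $A$ of degree at most $2\lceil\delta_2h\rceil$ with $\deg A-\#\operatorname{supp}A\geqslant\delta_2h$. Containing a given such $A$ imposes $\deg A$ conditions.

\begin{prop}\label{prop:limits}
For a datum of size at most $\theta h$, there is a closed set $\Bad\subset P_d$ of dimension at most $h-2n-\delta_1h$ such that every point outside $\Bad$ in the closure of the image of $X_\nu(\Sigma_0,\gamma)$ is good.
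\end{prop}

\begin{proof}
The space $X_\nu(\Sigma_0,\gamma)$ has dimension at least $\Delta=h(\nu)+2-2n_0$ everywhere. Since the $y_j$ are generic, Lemmas \ref{lem:facts}(b) and \ref{lem:defect} show that its locus of defect $j$ has dimension at most $\Delta-j$. So $M_\nu$ is dense in it.

A point $s$ of the closure therefore comes from a stable limit of graphs. This consists of a main component $f\colon\PP^1\to S$ and trees of rational curves attached at finitely many points. The point $s$ is determined by $f$, the points of attachment, and the classes of the trees. Let $K$ be the field generated by the $c_j$ and $y_j$, and put $\kappa=\Delta-\trdeg(s/K)$. It suffices to show that $s$ is good if $\kappa<2\delta_1h$.

Let $I_0$, $I_2$, $I_3$ be the sets of indices $j$ for which the tree at $c_j$ has degree zero, two, or at least three. Degree one cannot occur, because the tree contains $y_j$. By Lemma \ref{lem:facts}(a), $y_j$ has transcendence degree at most $0$, $1$, $2$ over $\Bbbk(c_j,f)$ in the three cases. Let $u$ be the number of points of attachment that are transcendental over $K(f)$. Then
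\begin{equation}\label{eq:trdeg}
\trdeg(s/K)\leqslant\trdeg(f/\Bbbk)+|I_2|+2|I_3|-2n_0+u .
\end{equation}

Suppose first that $f$ is nonconstant and does not map into a curve of degree one. A tree at a transcendental point passes through a generic point of the image of $f$, so it has degree at least two. Each tree thus contributes at most two thirds of its degree to \eqref{eq:trdeg}, and
\[
\kappa\geqslant\tfrac13\bigl(h(\nu)-h(f)\bigr)+\bigl(h(f)+2-\trdeg(f/\Bbbk)\bigr).
\]
Both terms are nonnegative. If $\kappa<2\delta_1h$, then the trees have total degree $O(\delta_1h)$. So $|I_0|\geqslant2$ and $f$ is nonspecial. Moreover $f$ is the generic point of a subvariety of codimension less than $2\delta_1h$ in $M_{[f]}$. Proposition \ref{prop:interp} and the remark above show that $s$ is good.

Suppose now that $f$ is constant, and put $m=0$, or that $f$ is an $m$-fold cover of a curve $E$ of degree one. Then $\trdeg(f/\Bbbk)\leqslant2m+2$, $|I_0|\leqslant1$, and $u\leqslant h(\nu)-m-2|I_2|-3|I_3|$. By \eqref{eq:trdeg},
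\[
\kappa\geqslant n_0-m-1 .
\]
It remains to show that $n_0-m\geqslant\eta h/2$, and we may assume $m>0$. Then $I_0=\emptyset$, so $m\leqslant h(\nu)-2n_0$. This suffices if $n_0\geqslant h(\nu)/3+\eta h/2$. Otherwise $n_0\geqslant F\cdot\nu+\eta h/2$ for some conic class $F$. If $F\cdot E=0$, then each of the $n_0$ trees joins a generic fibre to a singular fibre, which forces $F\cdot\nu\geqslant n_0$. So $F\cdot E>0$, and $m\leqslant F\cdot\nu$.
\end{proof}

We record a consequence of goodness and Lemma \ref{lem:free}(b).
\begin{enumerate}
\item[$(*)$] Let $(s,D)\in\cX_\nu$ with $s$ good. The part of $D$ supported on any set of $O(\delta_2h)$ points has degree $O(\delta_2h)$. If removing this part leaves disjoint divisors $D'$, then $(s,D')$ is $(n+\eta h)$-free.
\end{enumerate}

From now on $X_\nu(\Sigma,\gamma)$ denotes the open subset of $(n+\eta h)$-free points. It is smooth, of dimension $h-2n+O(\theta h)$, and it contains all points with $s$ good. The map to $P_d$ is quasi-finite. Removing the preimage of a set such as $\Bad$ therefore does not change cohomology in degrees below $\delta_1h$, and we remove such sets freely. In this sense $\mu_b$ is defined on $X_{\nu-H}(\Sigma,\gamma)$ for every $b\notin\Sigma$. Since $\PP^1\setminus\Sigma$ is connected,
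\begin{equation}\label{eq:homotopy}
\mu_b^*=\mu_a^*\quad\text{on }\rH^j(X_\nu(\Sigma,\gamma))\text{ for }j\leqslant\theta h .
\end{equation}

Every space $Y$ constructed below from the class $\nu$ contains a closed subspace $Y'$, the image under $\mu_a$ of the same construction for $\nu-H$. We write $\bH^j(Y)=\rH^j(Y,Y')$.

\begin{theorem}\label{thm:cond}
There is a constant $C_1$ such that $\bH^j(X_\nu(\Sigma,\gamma))=0$ for $j\leqslant i$ whenever the datum has size at most $\theta h-C_1(i+1)$.
\end{theorem}

We prove this by induction on $i\geqslant0$, and assume it for all smaller values until Section \ref{sec:together}. There we will increase the size of a datum by at most an absolute constant $C_0$. Call a datum \emph{admissible} if its size is at most $\theta h-C_1(i+1)+C_0$. If $C_1$ is large compared with $C_0$ and with the constants $C$ that occur below, the induction hypothesis gives the following.
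\begin{enumerate}
\item[$(**)$] Let $\kappa\geqslant1$. If the size of a datum exceeds that of an admissible one by at most $C(\kappa+1)$, then its groups $\bH^j$ vanish for $j\leqslant i-\kappa$.
\end{enumerate}

\begin{lemma}\label{lem:generic}
Let $X=X_\nu(\Sigma,\gamma)$ be admissible, let $c\notin\Sigma\cup\{a\}$, and let $y$ be generic over $\Omega$. Then $\bH^i(X)\to\bH^i(X_\nu(\Sigma+c,\gamma+y))$ is injective.
\end{lemma}

\begin{proof}
Stratify $X$ by the multiplicities $e=(e_1,\dots,e_r)$ of the $D_j$ at $c$. By $(*)$ and Lemma \ref{lem:free}, each stratum is smooth of codimension $|e|$. It maps smoothly, by restricting $s$ to $\max(1,|e|)\,c$, to a smooth stack of jets modulo units. On removing $e_jc$ from $D_j$, the fibres become the spaces of data of size larger by $O(|e|+1)$. By purity and $(**)$, a point of the base of total codimension $\kappa\geqslant1$ contributes only in degrees greater than $i-\kappa+2\kappa$. Now apply Lemma \ref{lem:fibre}.
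\end{proof}

\section{Attaching bubbles}\label{sec:glue}

Let $X=X_\nu(\Sigma,\gamma)$ be admissible, let $c\notin\Sigma\cup\{a\}$, and let $\beta$ be a class of bounded degree. Blow up $\PP^1\times\Aff^1$ at $(c,0)$. Choose a coordinate on the exceptional curve for which the node is $\infty$ and the strict transform of $\{c\}\times\Aff^1$ passes through $0$.

Let $G_\beta\to\Aff^1$ parametrize the following maps from the fibres of this family to $\cS$. Over $\Gm$ it is $X\times\Gm$. Over $0$, the exceptional curve carries a free map $g\colon\PP^1\to S$ of class $\beta$ with $g(\infty)\notin\bigcup E_j$, and the main component carries a point of
\[
X_g\coloneqq X_{\nu-\beta}(\Sigma+c,\gamma+g(\infty)).
\]
The obstructions vanish, so $G_\beta$ is smooth over $\Aff^1$. Its special fibre is smooth over the space of maps $g$, with fibres $X_g$. Contracting the exceptional curve gives a morphism $G_\beta\to\cX_\nu$. On $X_g$, it multiplies $s$ by $(t-c)^{H\cdot\beta}$ and adds $(E_j\cdot\beta)c$ to $D_j$.

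By $(**)$ and Lemma \ref{lem:fibre}, the groups $\bH^j$ of the special fibre and of $X$ vanish for $j<i$. The Gysin sequence gives
\[
\bH^i(G_\beta)\cong\bH^i(X\times\Gm)\cong\bH^i(X).
\]
So every $\xi\in\bH^i(X)$ extends uniquely to $G_\beta$. We write $\xi_g\in\bH^i(X_g)$ for the restriction of this extension.

The same construction applies to $X_\nu(\Sigma+c,\gamma+y)$, if we impose the value $y$ along the strict transform of $\{c\}\times\Aff^1$. In that case $\xi_g$ is defined for free maps $g$ with $g(0)=y$. In particular, $(\xi_{g_1})_{g_2}$ is defined for a \emph{chain} of free maps with $g_1(\infty)=g_2(0)$.

We say that a component $R$ of the space of free maps \emph{detects} $\xi\in\bH^i(X)$ if $\xi_g\neq0$ for the geometric generic point $g$ of $R$.

\begin{lemma}\label{lem:glue}
Let $\xi\in\bH^i(X)$ be defined over $\Omega$.
\begin{enumerate}[(a)]
\item If $\xi_g\neq0$ for some $g\in R$, then $R$ detects $\xi$.
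\item Let $(g_1,g_2)$ be a chain whose smoothings lie in $R$. If $(\xi_{g_1})_{g_2}\neq0$, then $R$ detects $\xi$. The converse holds if $g_2(\infty)$ is generic over $\Omega$.
\item If $g$ has class $2H$, then $\xi_g=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{lem:fibre}, applied to the special fibre of $G_\beta$ over $R$.

For (b), use the two-step expansion of $\PP^1$ at $c$ \cite{Li01}. This is a family over $\Aff^2$ whose central fibre is the main component with a chain of two rational curves attached. The coordinate $u_1$ smooths the node between the two bubbles, and $u_2$ smooths the node on the main component. The corresponding space $G$ of maps is smooth over $\Aff^2$, and $\xi$ extends uniquely to it as before.

Over $u_1\neq0$ and over $u_2\neq0$, the space $G$ is the product of $\Gm$ with a space $G_\beta$. Over $u_1=0$, with $g_1$ fixed, it is the space that defines $(\xi_{g_1})_{g_2}$. By uniqueness of extensions, the restriction of the extended class to the fibre over the chain is $(\xi_{g_1})_{g_2}$.

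The locus $u_2=0$ is smooth over a smooth space of bubbles. Let $\widehat R$ be the component of that space containing the chain. It has a dense open subset of the form $R\times\Gm$, so Lemma \ref{lem:fibre} gives the first assertion. For the converse, evaluation at the node is a smooth map $\widehat R\to S$. Over each of its fibres, the family of main components is constant. The restriction of a class to the members of a constant family is locally constant, and each connected component of the geometric generic fibre of $\widehat R\to S$ contains a generic point of $\widehat R$.

For (c), the contraction maps $G_{2H}$ into $X$, and the extension of $\xi$ is its pullback. So $\xi_g$ is a restriction of $\mu_c^*\mu_c^*\xi$. By \eqref{eq:homotopy}, $\mu_c^*$ kills the kernel and the cokernel of $\mu_a^*$. The long exact sequence of the pair then shows that $\mu_c^*\mu_c^*\xi=0$.
\end{proof}

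\section{Forcing bubbles}\label{sec:force}

The following proposition is the main step of the proof.

\begin{prop}\label{prop:force}
Let $X=X_\nu(\Sigma,\gamma)$ be admissible, and let $c\notin\Sigma\cup\{a\}$.
\begin{enumerate}[(I)]
\item If $0\neq\xi\in\bH^i(X)$, then $\xi_g\neq0$ for some free nonspecial map $g$ of degree at most four.
\item Let $y$ be generic over $\Bbbk$, and let $E$ be a line other than $E_1,\dots,E_r$. If $0\neq\xi\in\bH^i(X_\nu(\Sigma+c,\gamma+y))$, then $\xi_g\neq0$ for some free map $g$ of degree at most three with $g(0)=y$ and $E\cdot[g]>0$.
\end{enumerate}
\end{prop}

We prove the two parts together. In case (I) the bubble comes from making two marked points collide. In case (II) it comes from moving a point of $f^{-1}(E)$ to $c$.

In case (I), choose $y,y'$ jointly generic over $\Omega$, and enlarge $\Omega$ to contain them. Let $X^+$ be the total space of the family $X_\nu(\Sigma+c+c',\gamma+y+y')$, as $c'$ varies in $\PP^1\setminus(\Sigma\cup\{a,c\})$. Put $\varphi=c'-c$.

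In case (II), put $X^+=X_\nu(\Sigma+c,\gamma+y)$. Let $\mathsf e$ be the equation of the plane image of $E$, and put
\[
x_E=\mathsf e(s)\big/\prod_jx_j^{E\cdot E_j},\qquad\varphi=x_E(c).
\]
Then $x_E$ is a nonzero binary form of degree $E\cdot\nu$, it vanishes on $f^*E$, and $\varphi\neq0$ on $X^+$.

Let $\overline X$ be the closure of $X^+$ in $\cX_\nu\times\PP^1$ in case (I), and in $\cX_\nu$ in case (II), with the points over $\Bad$ removed. In case (II), $x_E$ extends to a nonzero form on $\overline X$. Let $Z\subset\overline X$ be the zero locus of $\varphi$, and let $\cP$ be the derived direct image of $\Ql$ from $X^+$ to $\overline X$. All of the constructions below apply equally to the subspace for $\nu-H$, compatibly with restriction. We continue to write $\bH$ for the resulting relative groups.

\subsection{Restriction to the boundary}

\begin{lemma}\label{lem:restrict}
The image of $\xi$ in $\bH^i(Z,\cP|_Z)$ is nonzero.
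\end{lemma}

\begin{proof}
We construct a complex $\cK$ on $P_d$ with three properties: $\cK[\dim X^+-1]\in{}^pD^{\geqslant0}$; off $\Bad$, it is the direct image of $\cP|_Z$; and $\xi$ has nonzero image in $\bH^i(P_d,\cK)$. This suffices, since the first property shows that $\cK$ has no cohomology supported on $\Bad$ in degrees at most $\theta h$. We use the standard exactness properties of the perverse $t$-structure \cite[Section 4.1]{BBD}.

In case (I), let $\cK$ be the restriction to $c'=c$ of the direct image of $\Ql$ under the quasi-finite map $X^+\to P_d\times\PP^1$. The first two properties are immediate. The class $\xi$ gives a section of the $i$th relative direct image on the line of the parameter $c'$. By Lemma \ref{lem:generic}, applied twice, this section is nonzero at the generic point. It is therefore nonzero in the stalk at $c$, and this stalk is $\bH^i(P_d,\cK)$ by proper base change.

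In case (II), let $A$ be the affine space of divisors of degree $E\cdot\nu$ that do not contain $c$. Let $\psi=\dv x_E\colon X^+\to A$, and let $\mathcal G$ be the direct image of $\Ql$ on $P_d\times A$. Define $\cK$ to be the cone of $R\mathrm{pr}_{1!}\mathcal G\to R\mathrm{pr}_{1*}\mathcal G$. Both terms lie in ${}^pD^{\geqslant\dim X^+}$, the first because $\mathrm{pr}_1$ is affine and the second because $X^+\to P_d$ is quasi-finite. This gives the first property, and the second holds because $x_E$ extends to $\overline X$. For the third, it suffices to prove that
\[
\rH_c^j(A,R\psi_*\Ql)=0\quad\text{for }j\leqslant\theta h .
\]
By Poincar\'e duality and Artin vanishing, applied to the sheaves $R^b\psi_!\Ql$, this holds if $2\codim W+\dim\psi(W)>\theta h$ for every irreducible $W\subset X^+$.

We may assume $\codim W\leqslant\theta h$. The generic point of $W$ is then good. By Lemma \ref{lem:defect}, its map $f$ moves in a family of codimension $O(\theta h)$ among the maps of its class that satisfy the conditions at $\Sigma_0$. On those maps, the differential of $f\mapsto f^*E$ has rank at least $\lfloor\eta h\rfloor$, because $f$ is $(n+2\eta h)$-free and $\deg f^*E\geqslant\varepsilon h/2$, up to an error $O(\theta h)$. Since $f^*E\leqslant\dv x_E$, we obtain $\dim\psi(W)\geqslant\eta h-O(\theta h)$.
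\end{proof}

\subsection{Local models}

For $e\in\mathbb N^r$, let $Z_e\subset Z$ be the locus where $D_j$ has multiplicity $e_j$ at $c$. Fix an integer $N$ larger than $H\cdot\beta$ for all effective classes $\beta$ of degree at most four.

Consider tuples $(\chi_1,\dots,\chi_r,\sigma)$, together with $c'$ in case (I). Here $\chi_j$ is a monic polynomial of degree $e_j$, and $\sigma\in V\otimes\Omega[t]/(Q)$ is taken modulo units. The modulus $Q$ is $(t-c)^N\prod\chi_j$, multiplied by $t-c'$ in case (I). Let $L^\circ$ be the locally closed substack defined by the following conditions:
\begin{itemize}
\item $\sigma\bmod\chi_j$ takes values in $V_j$;
\item the $\chi_j$ are pairwise coprime and nonzero at $c$, and $[\sigma(c)]=y$;
\item in case (I), also $c'\neq c$, $\chi_j(c')\neq0$ and $[\sigma(c')]=y'$.
\end{itemize}
Let $L$ be its closure, and let $\cP_L$ be the derived direct image of $\Ql$ from $L^\circ$ to $L$.

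Factoring $x_j=\chi_jx_j'$, with all $x_j'$ prime to $Q$, defines an \'etale neighbourhood of $Z_e$ in $\overline X$. Reduction of $s$ modulo $Q$ defines a morphism $\lambda$ from this neighbourhood to $L$.

Near a point of $Z_e$, we also split off from $D$ the part supported on $\Sigma$ and at the other points where two of the $D_j$ meet. All of this part is supported on $B\cup\Sigma_1$. Together with the restriction of $s$ to $\Sigma$, it defines a second local model $L_1^\circ\subset L_1$ in the same way. By $(*)$, $s$ and the remaining divisors form an $(n+\eta h)$-free point. The two moduli have total degree $n+O(\delta_2h)$. Lemma \ref{lem:free}(a) therefore shows that, \'etale locally, $\overline X$ is smooth over $L\times L_1$ and $X^+$ is the preimage of $L^\circ\times L_1^\circ$. So $\cP$ is locally the pullback of $\cP_L\boxtimes\cP_{L_1}$.

Up to a unit, $\varphi$ is the pullback of $\varphi_L=c'-c$ in case (I), and of $\varphi_L=\mathsf e(\sigma(c))/\prod\chi_j(c)^{E\cdot E_j}$ in case (II). We replace $L$ by the image of $\lambda$, which is open. Then $\varphi_L$ is regular, since regularity descends along smooth surjections.

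Let $T_e\subset\{\varphi_L=0\}$ be the locus where $\chi_j=(t-c)^{e_j}$ for all $j$. Let $\cK_e$ be the exceptional restriction to $T_e$ of $\cP_L|_{\varphi_L=0}$. Let $Y_e\subset Z_e$ be the open set on which the second local model takes values in $L_1^\circ$. By the K\"unneth formula, the exceptional restriction of $\cP|_Z$ to $Z_e$ is the direct image from $Y_e$ of $\lambda^*\cK_e$. Hence the contribution of $Z_e$ to $\bH^*(Z,\cP|_Z)$ is
\[
\bH^*(Y_e,\lambda^*\cK_e).
\]
The map $Y_e\to T_e$ is smooth. Its fibre over a point $\omega=\sigma$ is
\[
X(\omega)=X_{\nu+\sum e_jE_j}\bigl(\Sigma+(\deg Q)c,\ \gamma+\sigma\bigr),
\]
which is the space of a datum of size larger by $O(|e|+1)$. Put $\kappa(\omega)=\codim_L\omega-1$. Restriction to a principal divisor lowers perverse degrees by at most one, so the costalk of $\cK_e$ at $\omega$ lies in degrees at least $\kappa(\omega)$.

\subsection{The codimension of a bubble}

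Let $\omega\in T_e$, and let $z$ be a generic point of the fibre $X(\omega)$. Choose a trait in $\overline X$ with closed point $z$ whose generic point is a generic point of $X^+$. We may choose it in any prescribed local branch. By Lemma \ref{lem:free}(a), its generic point is honest outside $\Sigma$.

Take the stable limit of the graph of its map to $S$, marked at $c$ and, in case (I), at $c'$. Let $f$ be the main component, let $\beta$ be the class of the tree at $c$, and put $y_0=f(c)$. At $z$, the section $s$ vanishes to order $H\cdot\beta$ at $c$, and
\[
e_j=E_j\cdot\beta+o_j,\qquad o_j=\operatorname{ord}_cf^*E_j .
\]
Dividing $s$ by $(t-c)^{H\cdot\beta}$ and subtracting $(E_j\cdot\beta)c$ from $D_j$ gives a point of $X_{\nu-\beta}(\Sigma,\gamma)$ that is honest at $c$. This space has dimension $\dim X-h(\beta)$, and it is smooth over the jets of $S$ at $c$ near that point. Also $\dim X^+=\dim X-v$, where $v=3$ in case (I) and $v=2$ in case (II). Measuring $\codim y_0$ in $S_\Omega$, we obtain
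\begin{equation}\label{eq:cost}
\kappa(\omega)+1\geqslant h(\beta)+\max\Bigl(\sum o_j,\ \codim y_0\Bigr)-v .
\end{equation}
In particular $|e|\leqslant C(\kappa(\omega)+1)$.

Suppose now that $\kappa(\omega)=0$, so that $h(\beta)+\codim y_0\leqslant v+1$. The tree contains the $v-1$ jointly generic points $y,y'$ in case (I), or $y$ in case (II). It is not contracted: in case (I) because $y\neq y'$, and in case (II) because $x_E(c)=0$ and $y\notin E$. By Lemma \ref{lem:facts}(b), $h(\beta)\geqslant v$, and there are two possibilities.
\begin{itemize}
\item $h(\beta)=v$. The image of the tree is one of finitely many irreducible curves of degree $v$ defined over $\Omega$, and $y_0$ is a generic point of it.
\item $h(\beta)=v+1$. Then $y_0$ is generic over $\Omega$, so the tree contains $v$ jointly generic points. Its image is again an irreducible curve of degree $h(\beta)$.
\end{itemize}
In either case the marked points and the node have distinct images, so the tree has no contracted components. It is a single birational map $g$, and $y_0$ lies on no line. By Lemma \ref{lem:facts}(c), $g$ is free. In case (I) it is $2$-free and nonspecial. In case (II) we have $E\cdot\beta=\operatorname{ord}_cx_E>0$.

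\subsection{Proof of Proposition \ref{prop:force}}

By \eqref{eq:cost} and $(**)$, a point $\omega$ with $\kappa(\omega)\geqslant1$ has $\bH^j(X(\omega))=0$ for $j\leqslant i-\kappa(\omega)$. It therefore contributes nothing in degrees at most $i$. The points with $\kappa(\omega)=0$ correspond to the generic points of $Z$, and for them $\bH^j(X(\omega))=0$ when $j<i$. By Lemmas \ref{lem:fibre} and \ref{lem:restrict}, for some such $\omega$ the class $\xi$ has nonzero image in
\[
\bH^i(X(\omega))\otimes\rH^0(\cP_{L,\omega}).
\]
The second factor is the space of functions on the local branches of $L$ at $\omega$. Choose a branch and a connected component $X_0$ of $X(\omega)$ for which the corresponding component $\xi_0\in\bH^i(X_0)$ is nonzero. Let $z$ be the generic point of $X_0$, take a trait in the chosen branch, and let $g$ be the resulting bubble.

In case (II), let $G$ be the space $G_\beta$ with the condition $y$. In case (I), let $G\subset G_\beta$ be defined by the values $y$ and $y'$ along the strict transforms of the sections $c$ and $c'=c+u$, where $u$ is the coordinate on $\Aff^1$. Since $N>H\cdot\beta$, the jet $\omega$ determines $y_0$, so $X(\omega)\subset X_g$. The space $G$ is smooth over $\Aff^1$ along $X_0\times\{g\}$; in case (I) this uses that $g$ is $2$-free. Contraction maps $G$ to $\overline X$, and the trait lifts to $G$ through the point $(z,g)$.

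Pullback gives a map from $\cP|_{X_0}$ to the restriction to $X_0\times\{g\}$ of the derived direct image of $\Ql$ from $\{u\neq0\}\subset G$. On $\rH^0$, this is a morphism of constant sheaves on the connected space $X_0$. At $z$ it is evaluation on the chosen branch, so the same is true everywhere. On the other hand, the pullback of $\xi$ to $\{u\neq0\}$ is the restriction of the extension constructed in Section \ref{sec:glue}. Hence $\xi_g|_{X_0}=\xi_0\neq0$. \qed

\section{Putting everything together}\label{sec:together}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
Suppose that $0\neq\xi\in\bH^i(X)$, for a datum of size at most $\theta h-C_1(i+1)$. Choose $c\notin\Sigma\cup\{a\}$. By Proposition \ref{prop:force}(I) and Lemma \ref{lem:glue}(a), some component $R$ whose generic member is nonspecial detects $\xi$.

Let $g_1$ be the generic member of $R$, and let $E$ be any line other than the $E_j$. Apply Proposition \ref{prop:force}(II) to $\xi_{g_1}$, with $y=g_1(\infty)$. We obtain a free map $g_2$ of degree at most three with $E\cdot[g_2]>0$ and $(\xi_{g_1})_{g_2}\neq0$. By Lemma \ref{lem:glue}(b), the component containing the smoothings of this chain detects $\xi$. Its generic member is again nonspecial.

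The classes added in this way are nef. After an absolutely bounded number of steps, we reach a component $R$ of class $\beta$ that detects $\xi$, with $\beta-2H$ nef of degree at least three. The bound on the number of steps determines $C_0$.

By Lemma \ref{lem:facts}(d), we may take a generic free map $g_2$ of class $\beta-2H$. Let $g_1$ be a generic plane conic with $g_1(\infty)=g_2(0)$. The general smoothing of this chain is nonspecial, so it lies in $R$, again by Lemma \ref{lem:facts}(d). Now Lemma \ref{lem:glue}(b) gives $(\xi_{g_1})_{g_2}\neq0$, while Lemma \ref{lem:glue}(c) gives $\xi_{g_1}=0$. This contradiction completes the induction.
\end{proof}

For the sieve we need a slight refinement of Theorem \ref{thm:A}. Let $\Theta=(\Theta_0,\dots,\Theta_r)$ be disjoint reduced divisors defined over $\F_q$. Let $X_\nu^\Theta\subset X_\nu$ be the locus where $D$ is disjoint from $\Theta_0$ and $\Theta_j\leqslant D_j$ for $j\geqslant1$.

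\begin{theorem}\label{thm:theta}
Under the hypotheses of Theorem \ref{thm:A}, and for a suitable $\delta>0$, the following holds. If $\Theta$ has total degree at most $\delta h$, then there are Frobenius-equivariant isomorphisms
\[
\rH_c^{j-6}(X^\Theta_{\nu-H})(-3)\cong\rH_c^j(X_\nu^\Theta)\qquad\text{for }j\geqslant2\Bigl(h+2-\sum_{l\geqslant1}\deg\Theta_l\Bigr)-\delta h .
\]
\end{theorem}

\begin{proof}
Take $\nu_0=\nu$ and $a\notin\Theta$. By Lemma \ref{lem:defect} and Proposition \ref{prop:interp}, the points of $X_\nu$ and $X_{\nu-H}$ that are not good lie in dimension at most $(1-\delta_1)h$. We may therefore pass to the $(n+\eta h)$-free locus $Y\subset X_\nu^\Theta$. It is smooth, of dimension $h+2-\sum_{l\geqslant1}\deg\Theta_l$, and $Y'$ is smooth of dimension three less.

Choose $n$ further points $c_j\in\PP^1(\Bbbk)$. Stratify $Y$ as in Lemma \ref{lem:generic}, simultaneously at these points and at those of $\Theta$. Consider a point of the base of a stratum, of total codimension $\kappa$. At least $n-\kappa$ of the $c_j$ lie outside $D$ and carry jointly generic values. So the fibre is the space of a datum of size $O(\kappa+\deg\Theta)$.

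If $\kappa\leqslant\delta h$, Theorem \ref{thm:cond} shows that the groups $\bH^j$ of this fibre vanish for $j\leqslant2\delta h$, provided $\delta$ is small. If $\kappa>\delta h$, the point contributes only in degrees above $2\delta h$. By Lemma \ref{lem:fibre}, $\mu_a^*$ is an isomorphism in degrees below $2\delta h$. This map does not depend on $a\in\PP^1$, so it commutes with Frobenius. Poincar\'e duality gives the result, and the case $\Theta=\emptyset$ is Theorem \ref{thm:A}.
\end{proof}

\part{Manin's conjecture for split del Pezzo surfaces}

\section{Outline of the proof}

Section \ref{sec:count} combines Theorem \ref{thm:theta} with an ordinary sieve to compare $\#M_\alpha(\F_q)$ with $\#M_{\alpha+H}(\F_q)$. Letting $d$ tend to infinity identifies the constant. For a suitable contraction to $\PP^2$, this covers every class except those close to a face of the nef cone spanned by two conic classes. Section \ref{sec:quadric} reduces the remaining classes to the first case by an elementary argument on $\PP^1\times\PP^1$. Only one value of $\varepsilon$ is needed, and this is why the cone does not have to be shrunk.

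In this part $\varepsilon$ is an absolute constant, fixed in Section \ref{sec:final}. Hence $C$ and $\delta$ are absolute, and we decrease $\delta$ as needed. For large $p$, an error term $C^hq^{-\delta h}$ is at most $q^{-\delta h/2}$. Implied constants may depend on $q$.

\section{Counting via stabilization}\label{sec:count}

\begin{lemma}\label{lem:betti}
If $\|\nu\|$ and $\deg\Theta$ are $O(h)$, then the compactly supported Betti numbers of $X_\nu^\Theta$ have sum at most $C^h$. In particular $\#M_\alpha(\F_q)\leqslant C^{h(\alpha)}q^{h(\alpha)+2}$.
\end{lemma}

\begin{proof}
We argue as in \cite{DLTT25,FHL26}. Katz \cite{Katz} bounds the sum by $3(2+e)^{N+N'}$ for a closed subscheme of $\Aff^N$ defined by $N'$ equations of degree at most $e$.

First drop the condition that $s$ be nonspecial. The standard affine cells of $P_d$ and of the symmetric powers divide the resulting space into polynomially many pieces. On each piece, adjoin the quotients $z_i$, the B\'ezout coefficients of least degree for each pair $(x_i,x_j)$, and the inverses of the values of the $x_i$ on $\Theta_0$. This presents the piece by $O(h)$ equations of bounded degree in $O(h)$ variables.

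The same is true after imposing that $s$ be a multiple of a constant vector, or that its image lie in a given plane curve of bounded degree. It is also true for the incidence variety of pairs consisting of $(s,D)$ and a rational curve of degree two containing its image. The special locus consists of boundedly many loci of the first two kinds and a remaining part, over which this incidence variety is finite and bijective. Excision gives the bound. The last assertion follows from Lemma \ref{lem:defect} and Deligne's bound on weights.
\end{proof}

\begin{prop}\label{prop:recursion}
Let $\alpha=dH-\sum k_iE_i$ be nef, of degree $h$, with $E\cdot\alpha\geqslant\varepsilon h$ for all lines $E$ other than the $E_i$. Then
\[
\#M_\alpha(\F_q)=q^3\,\#M_{\alpha-H}(\F_q)+O(q^{(1-\delta)h}).
\]
\end{prop}

\begin{proof}
For disjoint divisors $D$, let $V_D\subset V\otimes\cO$ be the subsheaf of sections with values in $V_i$ along $D_i$. For a closed point $c$, write $D\pm c_i$ for the result of adding $\pm c$ to $D_i$. Write $[\Lambda]$ for the indicator that $s$ lies in $\Lambda$ at $c$. For a section $s$ of $V_D(d)$, the indicator of honesty at $c$ is
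\begin{equation}\label{eq:sieve}
\begin{cases}
1-\sum_i[V_{D+c_i}]+(r-1)[V_D(-c)]&\text{if }c\notin D,\\
1-[V_{D+c_i}]-[V_{D-c_i}(-c)]+[V_D(-c)]&\text{if }c\in D_i .
\end{cases}
\end{equation}
Multiply these expressions over all $c$, and sum over $X_\alpha(\F_q)$. In each term, divide $s$ by the base points that have been imposed and replace $D$ by the modified divisor $D'$. The only remaining conditions at $c$ have the form $c\in D_i'$ or $c\notin D'$. Hence
\[
\#M_\alpha(\F_q)=\sum_Ta_T\,\#X^{\Theta_T}_{\alpha-\beta_T}(\F_q).
\]
Here $T$ runs over the finite sets of closed points, each point carrying one of boundedly many labels. We have $|a_T|\leqslant C^{\deg T}$, $\|\beta_T\|\leqslant C\deg T$ and $\deg\Theta_T=\deg T$. The same formula holds for $\alpha-H$, with the same $a_T$, $\beta_T$ and $\Theta_T$.

Put $R=\delta'h$, where $\delta'$ is small in terms of the constant $\delta$ of Theorem \ref{thm:theta} for $\varepsilon/2$. The terms with $\deg T>R$ involve only points of $X_\alpha(\F_q)$ of defect greater than $R$, each with total weight at most $C^h$. By Lemmas \ref{lem:defect} and \ref{lem:betti}, there are at most $C^hq^{h+2-R}$ such points. The same applies to $\alpha-H$.

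There are at most $(Cq)^{R+1}$ terms with $\deg T\leqslant R$. For each of them, the trace formula, Theorem \ref{thm:theta}, Lemma \ref{lem:betti} and Deligne's bound give
\[
\#X^{\Theta_T}_{\alpha-\beta_T}(\F_q)-q^3\,\#X^{\Theta_T}_{\alpha-H-\beta_T}(\F_q)=O(C^hq^{h+CR-\delta h/3}).
\]
Summing over $T$ proves the proposition.
\end{proof}

\begin{prop}\label{prop:main term}
Under the hypotheses of Proposition \ref{prop:recursion}, with $\varepsilon\leqslant1/3$,
\[
\#M_\alpha(\F_q)=q^h\bigl(\tau(S)+O(q^{-\delta\min k_i})\bigr).
\]
\end{prop}

\begin{proof}
The hypotheses also hold for $\alpha+jH$, for all $j\geqslant0$. So $q^{-h}\#M_\alpha(\F_q)$ differs by $O(q^{-\delta h})$ from its limit as $d\to\infty$ with $k$ fixed.

Fix $D$. For large $d$, the sheaf $V_D(d)$ has $q^{3d+3-2|k|}$ sections. By \eqref{eq:sieve}, the proportion that are honest at $c$ is $1-rq_c^{-2}+(r-1)q_c^{-3}$ if $c\notin D$, and $(1-q_c^{-1})(1-q_c^{-2})$ if $c\in D$. The proportion that fail at a point $c$ of degree at most $d$ is $O_D(q_c^{-2})$. Failure at a point of larger degree forces $s\bmod V_i=0$ for some $i$. So the proportion of sections that are honest everywhere tends to the product of the local proportions. For large $d$, no map of this class is special.

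The limit is therefore $q^3(q-1)^{-1}A_k$, where
\[
\sum_kA_kz^k=\prod_c(1-q_c^{-1})\Bigl(1+\frac1{q_c}+\frac{1-r}{q_c^2}+(1-q_c^{-2})\sum_{i=1}^r\frac{z_i^{\deg c}}{q_c-z_i^{\deg c}}\Bigr).
\]
This series equals $G(z)\prod_i(1-z_i)^{-1}(1-z_i/q)^{-1}$, where $G$ is an Euler product that converges absolutely for $|z_i|<q^{1/2}$. Hence
\[
A_k=(1-q^{-1})^{-r}G(1,\dots,1)+O(q^{-\min k_i/4}).
\]
At $z=(1,\dots,1)$, the large bracket equals $1+(r+1)q_c^{-1}+q_c^{-2}=\#S(\F_{q_c})/q_c^2$. It follows that $q^3(q-1)^{-1}(1-q^{-1})^{-r}G(1,\dots,1)=\tau(S)$.
\end{proof}

\section{Classes near a quadric face}\label{sec:quadric}

Let $\alpha$ be nef. Choose the contraction to $\PP^2$ so that $d=H\cdot\alpha$ is minimal, and order the $k_i$ decreasingly. A quadratic transformation cannot decrease $d$, so
\begin{equation}\label{eq:chamber}
k_1\geqslant\dots\geqslant k_r\geqslant0,\qquad k_0\coloneqq d-k_1-k_2\geqslant k_3 .
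\end{equation}
Such a class is a nonnegative combination of the nef classes $H-E_1$, $2H-E_1-E_2$, $H$, and $3H-E_1-\dots-E_j$ for $3\leqslant j\leqslant r$. The coefficients of all but the first two have sum $k_0$. A line other than the $E_i$ meets each of these remaining classes positively. Hence
\begin{equation}\label{eq:lines}
E\cdot\alpha\geqslant k_0\text{ for every line }E\neq E_1,\dots,E_r,\qquad m(\alpha)=k_r .
\end{equation}
Put $a_1=d-k_1$ and $a_2=d-k_2$, so that $a_1\leqslant a_2$. Put $F_1=H-E_1$ and $\varepsilon_0=10^{-3}$.

\begin{lemma}\label{lem:quadric}
If $a_1\geqslant1$, $a_2\geqslant2$ and $k_0\leqslant\varepsilon_0a_2$, then
\[
\#M_\alpha(\F_q)=q^2\,\#M_{\alpha-F_1}(\F_q)+O(q^{(1-\delta)h(\alpha)}).
\]
\end{lemma}

\begin{proof}
Contracting $H-E_1-E_2,E_3,\dots,E_r$ presents $S$ as the blow-up of $\PP^1\times\PP^1$ at $r-1$ points, no two of which lie on a ruling. Let $l_i$ and $l_i'$ be the linear forms vanishing at the coordinates of these points. A map of class $\alpha$ is a pair of maps $(u,v)$, of degrees $a_1$ and $a_2$, such that each $\gcd(l_i(u),l_i'(v))$ has a prescribed degree, which is at most $k_0$. Subtracting $F_1$ lowers $a_2$ by one and changes nothing else. The only classes satisfying \eqref{eq:chamber} that contain nonconstant special maps have $a_1=0$ or $k_0=a_2/2$, so no special maps occur here. Note that $h=h(\alpha)$ is comparable to $a_2$.

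Fix $u$ and divisors $D_i\leqslant\dv l_i(u)$ of the prescribed degrees. There are at most $C^hq^{2a_1+1}$ choices. By M\"obius inversion, the number of admissible pairs $v$ of binary forms is
\[
\sum_{B}\ \sum_{\Theta_i\leqslant\dv l_i(u)-D_i}\mu(B)\prod_i\mu(\Theta_i)\cdot\#\{v\neq0: B\mid v,\ D_i+\Theta_i\mid l_i'(v)\text{ for all }i\}.
\]
Put $R=a_2/4r$. Suppose that $B$ and all the $\Theta_i$ have degree at most $R$. Then the term counts the nonzero sections of a subsheaf of $\cO(a_2)^2$ whose $\rH^1$ vanishes, even after twisting by $\cO(-1)$. The number of all sections is multiplied by exactly $q^2$ when $a_2-1$ is replaced by $a_2$. The zero sections contribute $O(C^hq^R)$ in total.

The terms with $\deg B>R$ contribute $O(C^hq^{2a_2-R})$. So do those with some $\deg\Theta_i>R$, since each $v$ has at most $2^{a_2}$ divisors $B$. Finally, $2a_1+2a_2\leqslant h+rk_0\leqslant h+R/2$, and the lemma follows.
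\end{proof}

\section{Proof of the main result}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $\varepsilon=\varepsilon_0/4$, and normalize $\alpha$ as in \eqref{eq:chamber}. If $a_1=0$, then $\alpha$ is a multiple of $F_1$. In that case $M_\alpha$ is empty and $m(\alpha)=0$, so \eqref{eq:heights} holds.

Otherwise, apply Lemma \ref{lem:quadric} as long as its hypotheses hold, interchanging $E_1$ and $E_2$ when necessary. This preserves \eqref{eq:chamber} and the numbers $k_0,k_3,\dots,k_r$. Let $\alpha^*$ be the final class. Summing the errors gives
\[
q^{-h(\alpha)}\#M_\alpha(\F_q)=q^{-h(\alpha^*)}\#M_{\alpha^*}(\F_q)+O(q^{-\delta k_0}).
\]
If $k_0=0$, then $\alpha^*$ is bounded and $m(\alpha)=0$, so \eqref{eq:heights} follows. If $k_0>0$, then $k_0>\varepsilon_0a_2(\alpha^*)\geqslant\varepsilon h(\alpha^*)$. By \eqref{eq:lines}, Proposition \ref{prop:main term} applies to $\alpha^*$. Since $m(\alpha)=k_r\leqslant k_0$, this proves \eqref{eq:heights}.

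A nonspecial map has nef class. A special point of $U(\F_q(t))$ lies on one of the finitely many rational curves of degree two defined over $\F_q$, or is constant. Such points contribute $O(q^n)$ to $N(U,n)$.

Since lines have degree one, the number of nef classes of degree $n$ is $\alpha(S)n^{\rho-1}+O(n^{\rho-2})$. For each $j$, at most $O(n^{\rho-2})$ of them have $m(\alpha)=j$. Therefore \eqref{eq:heights} gives
\[
\sum_{h(\alpha)=n}\#M_\alpha(\F_q)=q^n\bigl(\alpha(S)\tau(S)n^{\rho-1}+O(n^{\rho-2})\bigr).
\]
Summing over the degrees up to $n$ completes the proof.
\end{proof}

\begin{thebibliography}{DLTT25}

\bibitem[BLRT23]{BLRT23} R.~Beheshti, B.~Lehmann, E.~Riedl and S.~Tanimoto, \emph{Rational curves on del Pezzo surfaces in positive characteristic}, Trans. Amer. Math. Soc. Ser. B \textbf{10} (2023); arXiv:2110.00596.

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

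\bibitem[BFG26]{BFG26} C.~Bernert, L.~Faisant and J.~Glas, \emph{Motivic counting of curves on split quintic del Pezzo surfaces}, arXiv:2603.27668.

\bibitem[Bou11]{Bou11} D.~Bourqui, \emph{Fonction z\^eta des hauteurs des vari\'et\'es toriques non d\'eploy\'ees}, Mem. Amer. Math. Soc. \textbf{211} (2011).

\bibitem[DLTT25]{DLTT25} R.~Das, B.~Lehmann, S.~Tanimoto and P.~Tosteson, \emph{Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces}, with an appendix by W.~Sawin and M.~Shusterman, arXiv:2506.17071.

\bibitem[DT24]{DT24} R.~Das and P.~Tosteson, \emph{Homology of spaces of curves on blowups}, arXiv:2405.12968.

\bibitem[Deb01]{Deb01} O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem[Del77]{Del77} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. \textbf{569}, Springer, 1977.

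\bibitem[Dri02]{Dri02} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[FHL26]{FHL26} E.~Feng and M.~Hase-Liu, \emph{Betti bounds for spaces of curves on varieties and Manin's conjecture for quartic del Pezzo surfaces}, arXiv preprint, August 2026.

\bibitem[FMT89]{FMT89} J.~Franke, Yu.~Manin and Yu.~Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989), 421--435.

\bibitem[Gla25]{Gla25} J.~Glas, \emph{Linear growth and moduli spaces of rational curves}, preprint, 2025.

\bibitem[Kat01]{Katz} N.~Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem[LRT]{LRT} B.~Lehmann, E.~Riedl and S.~Tanimoto, \emph{Codimension of jumping loci}, preprint.

\bibitem[LT24]{LT24} B.~Lehmann and S.~Tanimoto, \emph{Classifying sections of del Pezzo fibrations, I}, J. Eur. Math. Soc. \textbf{26} (2024).

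\bibitem[LT26]{LT26} B.~Lehmann and S.~Tanimoto, \emph{Geometric Manin's conjecture in characteristic $p$}, arXiv:2601.09227.

\bibitem[Li01]{Li01} J.~Li, \emph{Stable morphisms to singular schemes and relative stable morphisms}, J. Differential Geom. \textbf{57} (2001), 509--578.

\bibitem[Pey95]{Pey95} E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem[Pey21]{Pey21} E.~Peyre, \emph{Beyond heights: slopes and distribution of rational points}, in Arakelov geometry and Diophantine applications, Lecture Notes in Math. \textbf{2276}, Springer, 2021.

\bibitem[Tan25]{Tan25} S.~Tanimoto, \emph{The spaces of rational curves on del Pezzo surfaces via conic bundles}, arXiv:2506.18239.

\bibitem[Tan26a]{Tan26a} S.~Tanimoto, \emph{On Manin's conjecture for quartic del Pezzo fibrations}, arXiv:2608.28471.

\bibitem[Tan26b]{Tan26b} S.~Tanimoto, \emph{On the linear growth conjecture for del Pezzo fibrations}, arXiv:2612.11080.

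\bibitem[Tes09]{Tes09} D.~Testa, \emph{The irreducibility of the spaces of rational curves on del Pezzo surfaces}, J. Algebraic Geom. \textbf{18} (2009), 37--61.

\end{thebibliography}

\end{document}
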